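\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=3.2cm,right=3.2cm,bottom=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Wcl}{\mathscr{W}}
\newcommand{\Ex}{\mathsf{E}}
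\newcommand{\bC}{\mathbf{C}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\step}[1]{\par\vspace{1ex}\noindent\textit{#1}\par\vspace{0.5ex}}

\begin{document}

\title[Optimal boundary regularity of Allen-Cahn limit-interfaces]{Optimal boundary regularity of Allen-Cahn limit-interfaces with bounded Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove optimal regularity up to the boundary for limit-interfaces of Neumann solutions to the Allen-Cahn equation with bounded energy and bounded Morse index. The ambient Riemannian manifold may have any dimension $n\geq 3$, and no convexity of its boundary is assumed. Outside a closed set of Hausdorff dimension at most $n-8$, the limit-interface is a smooth embedded free boundary minimal hypersurface with integer multiplicities. It inherits the index bound, even when variations across the touching set are counted, and equipartition of energy holds on the boundary. This completes the Allen-Cahn min-max construction of free boundary minimal hypersurfaces. The proof applies Wickramasekera's interior theorem to reflected blow-up limits and does not require a free boundary version of that theorem.
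\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $(M^n,g)$, $n\geq3$, be a smooth Riemannian manifold with boundary, not necessarily compact or complete, and let $\nu$ be the outward unit normal of $\partial M$. This paper concerns the limit as $\ep\to0$ of solutions to
\begin{equation}\label{E:AC}
\ep^2\Delta u=W'(u)\quad\text{in }M,\qquad \partial_\nu u=0\quad\text{on }\partial M.
\end{equation}
The potential $W\geq0$ is smooth and has exactly three critical points $-1<\gamma<1$, all non-degenerate. We assume that $W(\pm1)=0$ and that $W''$ has a positive lower bound outside $(-1,1)$. The energy density, the discrepancy and the second variation are
\[
e(u)=\frac\ep2|\nabla u|^2+\frac{W(u)}\ep,\qquad \xi(u)=\frac\ep2|\nabla u|^2-\frac{W(u)}\ep,
\]
\[
Q_u(\phi,\zeta)=\int_M\ep\langle\nabla\phi,\nabla\zeta\rangle+\frac{W''(u)}{\ep}\phi\zeta .
\]
We write $Q_u(\phi)=Q_u(\phi,\phi)$. Test functions are Lipschitz and compactly supported, and they need not vanish on $\partial M$. The \emph{Morse index} of $u$ is the index of $Q_u$. We call $u$ \emph{stable} in a relatively open set $O\subset M$ if $Q_u(\phi)\geq0$ whenever $\spt\phi\subset O$.

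\begin{assumptions}\label{As:main}
The functions $u_i$ solve \eqref{E:AC} with $\ep=\ep_i\to0$, and:
\begin{itemize}
\item[(A1)] $\sup_i\int_K e(u_i)<\infty$ for every compact $K\subset M$;
\item[(A2)] $\sup_i\|u_i\|_{L^\infty(M)}<\infty$;
\item[(A3)] the Morse index of every $u_i$ is at most $I$.
\end{itemize}
\end{assumptions}

Along a subsequence, the energy of $u_i$ concentrates on an integral $(n-1)$-varifold $V$, the \emph{limit-interface} (Theorem \ref{T:LPS}). Our goal is to determine the structure of $V$ at $\partial M$.

\subsection{Background and motivations}

\subsubsection{The interior theory}
Hutchinson and Tonegawa \cite{HT00} showed that limit-interfaces are stationary integral varifolds. For stable solutions, Tonegawa \cite{Ton05} obtained a stability inequality in the limit. Tonegawa and Wickramasekera \cite{TW12} then ruled out classical singularities and applied Wickramasekera's theorem \cite{Wic14}, so that the limit is smooth outside a set of dimension at most $n-8$. Guaraco \cite{Gua18} extended this to solutions of bounded index in manifolds and used it to construct closed minimal hypersurfaces. The index of the limit was bounded by Hiesmayr \cite{Hie18} and Gaspar \cite{Gas20}.

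\subsubsection{The Neumann problem}
Li, Parise and Sarnataro \cite{LPS24} proved that (A1) and (A2) make $V$ integral and free boundary stationary. Without (A3), the limit may be a multiple of a non-minimal boundary, as in the examples of Malchiodi, Ni and Wei \cite{MNW07,MW07}.

The closest earlier result is the main theorem of their second paper \cite[Theorem 1.2]{LPS26}, which treats stable solutions. It asserts that $V$ is a curvature varifold with boundary, that it satisfies a stability inequality with non-sharp constants, that $\delta V$ is singular with respect to $\|V\|$, and that classical tangent cones occur only on an $\Hcal^{n-2}$-null set. Smoothness at the boundary is left there to a future free boundary version of \cite{Wic14}. Dey, Du, Parise and Sarnataro \cite{DDPS26} proved second order estimates for stable layers meeting $\partial M$ orthogonally, for $n\leq10$ and under an a priori curvature bound. They announce min-max applications for $n\leq4$.

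\subsubsection{Free boundary minimal hypersurfaces}
The Almgren-Pitts theory with free boundary is due to Li and Zhou \cite{LZ21} for $3\leq n\leq7$, with index bounds in \cite{GLWZ21}. Bellettini, Li, Parise and Sarnataro \cite{BLPS26} extended the existence theorem to all dimensions by proving a free boundary analogue of the Schoen-Simon theory \cite{SS81}. Their compactness theorem assumes that the singular set has locally finite $\Hcal^{n-3}$-measure, which was not known for limit-interfaces. Zhang and Zhu \cite{ZZ26} study the boundary mass of almost minimizing varifolds.

\subsection{Main results}

By a \emph{free boundary minimal hypersurface} we mean a smooth embedded hypersurface $\Sigma\subset M$ with zero mean curvature whose (possibly empty) boundary lies in $\partial M$, and which meets $\partial M$ orthogonally along $\partial\Sigma$. It may also meet $\partial M$ tangentially, along the \emph{touching set} $(\Sigma\cap\partial M)\setminus\partial\Sigma$. Its Jacobi form is
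\[
\Jcal(\phi)=\int_\Sigma|\nabla^\Sigma\phi|^2-\big(|B_\Sigma|^2+\Ric(N,N)\big)|\phi|^2\,d\Hcal^{n-1}-\int_{\partial\Sigma}\sff(N,N)|\phi|^2\,d\Hcal^{n-2}.
\]
Here $N$ is a local unit normal, $B_\Sigma$ is the second fundamental form of $\Sigma$, and $\sff(X,Y)=\langle\nabla_X\nu,Y\rangle$ is that of $\partial M$. We consider $\Jcal$ both on compactly supported normal vector fields and on compactly supported functions. The two agree when $\Sigma$ is two-sided. No condition is imposed on $\phi$ along $\partial\Sigma$ or on the touching set.

A point of $\spt\|V\|$ is \emph{regular} if, near that point, $V$ is a positive integer multiple of a free boundary minimal hypersurface. From now on $\Sigma$ denotes the set of regular points, $\theta$ the locally constant multiplicity on $\Sigma$, and $\Scal=\spt\|V\|\setminus\Sigma$ the closed singular set. Put $h_0=\int_{-1}^1\sqrt{2W}$.

\begin{theorem}\label{T:main}
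Under Assumptions \ref{As:main}, every limit-interface $V$ has the following properties.
\begin{itemize}
\item[(1)] (Optimal regularity) The singular set $\Scal$, boundary points included, is empty if $n\leq7$, is discrete if $n=8$, and has Hausdorff dimension at most $n-8$ in general. In particular $V=\theta|\Sigma|$.
\item[(2)] (Index bound) The index of $\Jcal$ on $\Sigma$ is at most $I$, both on normal vector fields and on functions.
\item[(3)] (Boundary energy) We have $\xi(u_i)\to0$ in $L^1_{loc}(\partial M)$, and
\[
h_0^{-1}e(u_i)\,\Hcal^{n-1}\mres\partial M\ \rightharpoonup\ \|\delta V\|=\theta\,\Hcal^{n-2}\mres\partial\Sigma .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Part (1) is sharp. Boundary singularities of dimension $n-8$ occur for stable solutions, and the touching set of a stable limit-interface can be any closed subset of a hypersurface (Appendix \ref{A:examples}). The theorem also holds for $n=2$ and $I=0$, as one sees by applying it to $M\times S^1$.
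\end{remark}

\begin{remark}
Since $\Hcal^{n-3}(\Scal)=0$, the usual cutoff argument extends stability inequalities across $\Scal$. For $I=0$, part (2) therefore gives, for all $\psi\in C^1_c(M)$,
\[
\int\big(|B_\Sigma|^2+\Ric(N,N)\big)\psi^2\,d\|V\|+\int\sff(N,N)\psi^2\,d\|\delta V\|\leq\int|\nabla^\Sigma\psi|^2\,d\|V\|.
\]
This is the sharp form of the inequality in \cite[Theorem 1.2(2)]{LPS26}. The validity of this boundary term, and the equipartition statement in (3), are both left open in \cite{LPS26}.
\end{remark}

By the maximum principle, the touching set is empty wherever $\partial M$ is strictly mean-convex. Hence the solutions in \cite{MNW07,MW07} have unbounded index, as stated in \cite[Corollary 1.4]{LPS26}. We also obtain the free boundary counterpart of Guaraco's construction.

\begin{corollary}\label{C:minmax}
Let $M$ be compact and connected. The mountain-pass solutions of \eqref{E:AC} for $W(t)=\frac14(1-t^2)^2$ have a non-zero limit-interface. Its regular part is a free boundary minimal hypersurface of index at most one, and its singular set is as in Theorem \ref{T:main}(1).
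\end{corollary}

Existence alone was known from \cite{LZ21,BLPS26}. The new points in the corollary are the construction and, for $n\geq8$, the index bound.

\subsection{Main ideas and key challenges}

\subsubsection{Reflection after blow-up}
The double of $M$ carries only a Lipschitz metric, so \cite{Wic14} does not apply to it. We reflect only after blowing up, when the boundary has become flat. Every blow-up of $V$, including those with moving centres, is again a limit of essentially stable solutions. We use this to show that its double satisfies the hypotheses of \cite{Wic14} in $\R^n$.

The resulting Liouville theorem implies that flatness at one scale persists at all smaller scales and all nearby boundary points. This gives no rate of decay, but none is needed. If the tangent cone is orthogonal to $\partial M$, we can separate the sheets and apply the multiplicity one theorem of Gr\"uter and Jost \cite{GJ86} to each of them. If it is parallel to $\partial M$, we show that $V$ is stationary across $\partial M$ and use the interior theory. The argument depends on the Allen-Cahn approximation, and we do not prove a free boundary version of \cite{Wic14} for general varifolds.

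\subsubsection{The energy carried by the boundary}
The first variation of $V$ is the limit of the boundary energy. In the parallel case we must show that this limit vanishes. The Sternberg-Zumbrun inequality \cite{SZ98} controls the gradient term but not the potential term. For the latter we use stability again, through the Cauchy-Schwarz inequality for $Q_u$ applied to the normal derivative of $u$ and a function concentrated in a collar of width $\ep$. This step appears to be missing from \cite{LPS26} (see Remark \ref{R:gap}), and our proof does not use the main theorem of that paper.

\subsubsection{Classical cones and the index}
We exclude classical cones by the planar slicing argument of \cite{TW12}, which was adapted to the boundary in \cite{LPS26}. A $BV$ estimate replaces the fine analysis of transition layers used there; compare the use of Allard's strong constancy lemma in \cite{DRP25}. The resulting lemma does not involve the equation, so it applies to reflected solutions. The index bound follows the inner variation method of Le \cite{Le11} and Gaspar \cite{Gas20}, extended to vector fields that are not tangent to $\partial M$.

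\subsection{Organization of the paper}
Section \ref{S:prelim} fixes notation and states the results we quote. Section \ref{S:stability} derives the consequences of stability, and Section \ref{S:blowups} studies blow-up limits. Section \ref{S:regularity} proves Theorem \ref{T:main} and Corollary \ref{C:minmax}. The examples are in Appendix \ref{A:examples}.

\section{Definitions, Notations and Preliminaries}\label{S:prelim}

\subsection{Ambient geometry}
Extend $M$ to a Riemannian manifold $\tM$ without boundary. Near $\partial M$, let $d$ be the distance to $\partial M$ and $\pi$ the nearest point projection. In Fermi coordinates centred at a boundary point we have $M=\{x_n\geq0\}$, $d=x_n$, $\nabla d=\partial_n$ and $g_{ij}(0)=\delta_{ij}$.

Regularity is a local question, so we may assume that $\tM$ is isometrically embedded in some $\R^L$. We write $B_r(y)$ for the intersection of $\tM$ with a Euclidean ball, and $\eta_{y,r}(z)=(z-y)/r$. We identify a plane $S$ with the orthogonal projection onto it, and write $N_S$ for a unit normal to $S$ in $T\tM$.

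Fix a smooth even function $\chi$, non-increasing on $[0,\infty)$, with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $(-2,2)$. Constants $C$ may depend on the compact set and the test functions under consideration, but not on $i$.

\subsection{Limit-interfaces}
Put $G=\sqrt{2W}$, a locally Lipschitz function. For a solution $u$, set $\mu_u=h_0^{-1}\ep|\nabla u|^2\,\Hcal^n\mres M$. Where $\nabla u\neq0$, set $N_u=\nabla u/|\nabla u|$ and $\Acal_u=\nabla N_u$. The varifold $V^u$ has weight $\mu_u$ and tangent plane $N_u^\perp$.

\begin{theorem}[{\cite[Theorem 3.3]{LPS24}}]\label{T:LPS}
Assume (A1) and (A2). Along a subsequence, $\xi(u_i)\to0$ in $L^1_{loc}(M)$ and $V^{u_i}$ converges to an integral varifold $V$ in $\tM$, supported in $M$. Moreover $V$ is free boundary stationary: $\delta V(X)=0$ for every compactly supported $X$ tangent to $\partial M$.
\end{theorem}

We fix such a subsequence. Then $e(u_i)\Hcal^n\rightharpoonup h_0\|V\|$. Since $\big|G(u)|\nabla u|-\ep|\nabla u|^2\big|\leq2|\xi(u)|$, the weight $\ep|\nabla u|^2$ in $V^u$ can be replaced by $G(u)|\nabla u|$ without changing the limit.

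Multiplying \eqref{E:AC} by $Xu=\langle X,\nabla u\rangle$, for a compactly supported vector field $X$, gives
\[
\int_M e(u)\Div X-\ep\langle\nabla_{\nabla u}X,\nabla u\rangle=\int_{\partial M}e(u)\langle X,\nu\rangle .
\]
With $X=-\psi\nabla d$ and $\psi\geq0$ we obtain
\begin{equation}\label{E:trace}
\int_{\partial M}\psi\,e(u)\leq C\int_M(\psi+|\nabla\psi|)\,e(u).
\end{equation}
It follows that $h_0^{-1}e(u_i)\Hcal^{n-1}\mres\partial M$ converges to a Radon measure $\sigma$, which is determined by
\begin{equation}\label{E:sigma}
\delta V(X)=\int\langle X,\nu\rangle\,d\sigma\qquad\text{for all compactly supported }X.
\end{equation}
The interior and boundary monotonicity formulae (\cite{GJ86}; see also \cite[Section 3.2]{LPS26}) and \eqref{E:trace} give, for small $r$ and locally uniformly in $y\in\spt\|V\|$,
\begin{equation}\label{E:density}
C^{-1}r^{n-1}\leq\|V\|(B_r(y))\leq Cr^{n-1},\qquad\sigma(B_r(y))\leq Cr^{n-2}.
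\end{equation}
Near $\Sigma$, \eqref{E:sigma} shows that $\sigma=\theta\Hcal^{n-2}\mres\partial\Sigma$.

\subsection{Regularity theorems}
A \emph{classical cone} is a stationary cone whose support consists of three or more distinct half-hyperplanes with a common boundary, called its spine.

\begin{definition}
Let $O$ be open in a Riemannian $n$-manifold without boundary. The class $\Wcl(O)$ consists of the stationary integral $(n-1)$-varifolds in $O$ whose regular part is stable under compactly supported normal variations and which have no classical tangent cone.
\end{definition}

\begin{theorem}[Wickramasekera \cite{Wic14}, Schoen-Simon \cite{SS81}]\label{T:Wic}\
\begin{itemize}
\item[(a)] The singular set of a varifold in $\Wcl(O)$ is empty if $n\leq7$, is discrete if $n=8$, and has dimension at most $n-8$ in general.
\item[(b)] Let $O\subset\R^n$ be open and convex, and let $g_k$ be metrics converging smoothly to the Euclidean one. Suppose that $Y_k\in\Wcl(O)$ with respect to $g_k$ and that $Y_k\to m|P\cap O|$ for a hyperplane $P$. Then, on compact subsets of $O$ and for large $k$, $\spt\|Y_k\|$ is a union of at most $m$ disjoint graphs over $P$, which converge smoothly to $P$.
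\end{itemize}
\end{theorem}

See \cite[Sections 3 and 18]{Wic14}. Given (a), part (b) also follows from \cite[Theorem 1]{SS81}. As in \cite{TW12}, the absence of classical tangent cones implies the structural hypothesis of \cite{Wic14} by Hopf's lemma.

We often combine (b) with the following standard fact. If a stationary integral varifold in a Euclidean ball has tangent plane $P$ almost everywhere, then it is invariant under translations along $P$, and so it is a locally finite sum of integer multiples of discs parallel to $P$.

\begin{theorem}[{Gr\"uter-Jost \cite[Theorem 4.13]{GJ86}}]\label{T:GJ}
For $x\in\partial M$ there are $\delta,\rho_0>0$ with the following property. Let $\rho<\rho_0$, and let $Y$ be a free boundary stationary integral varifold in $B_\rho(x)$, supported in $M$, with $x\in\spt\|Y\|$ and $\|Y\|(B_\rho(x))\leq(\frac12+\delta)\omega_{n-1}\rho^{n-1}$. Then near $x$ the support of $Y$ is a free boundary minimal hypersurface with $x$ in its boundary.
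\end{theorem}

The theorem in \cite{GJ86} is Euclidean. It applies in $\R^L$, where $Y$ has bounded mean curvature and free boundary on the hypersurface swept out by the normal spaces of $\tM$ along $\partial M$. It gives a $C^{1,\alpha}$ graph, which is smooth by Schauder theory.

\section{Consequences of stability}\label{S:stability}

\subsection{Local stability and the curvature bound}

\begin{lemma}\label{L:ball}
For each $x\in M$ there are a ball $B=B_r(x)$, a subsequence, and radii $s_i\to0$ such that $u_i$ is stable in $M\cap B\setminus\overline{B_{s_i}(x)}$.
\end{lemma}

\begin{proof}
Otherwise, for every small $r$ there is $s<r$ such that $u_i$ is unstable in $M\cap B_r(x)\setminus\overline{B_s(x)}$ for all large $i$. This produces $I+1$ disjoint annuli in which $u_i$ is unstable, contrary to (A3).
\end{proof}

We call $B$, and any smaller concentric ball, a \emph{stability ball} of $x$.

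If $u$ is stable in $O$ and $\psi\in C^1_c(O)$, then
\begin{equation}\label{E:SZ}
\int|\Acal_u|^2\psi^2\,d\mu_u\leq\int\big(|\nabla\psi|^2+C\psi^2\big)\,d\mu_u+C\int_{\partial M}\psi^2e(u),
\end{equation}
where $C$ depends only on $W$ and on bounds for $\Ric$ and $\sff$. This follows by inserting $\psi|\nabla u|$ in $Q_u$ and using Bochner's formula together with $\partial_\nu|\nabla u|^2=-2\sff(\nabla u,\nabla u)$; see \cite{SZ98} and \cite[Proposition 4.7]{LPS26}. By (A1) and \eqref{E:trace}, the right-hand side is bounded along our sequence.

We will also use that the component of $\nabla\log|\nabla u|$ tangent to the level sets equals $\nabla_{N_u}N_u$, and so is bounded by $|\Acal_u|$.

\subsection{Second variation along vector fields}
Let $X$ be a smooth compactly supported vector field. Put $K=\mathcal L_Xg$, and let $(\nabla X)^*$ be the adjoint of $p\mapsto\nabla_pX$. Define the quadratic form
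\[
q_X(p)=K(p,(\nabla X)^*p)-\tfrac12(\nabla_XK)(p,p)-\tfrac12(\Div X)K(p,p)+\langle X,p\rangle\langle\nabla\Div X,p\rangle .
\]
On $\partial M$ write $X=X^\top+f\nu$ and $v=u|_{\partial M}$. By \eqref{E:AC},
\begin{equation}\label{E:unn}
\ep\,u_{\nu\nu}=\frac{W'(v)}{\ep}-\ep\Delta_{\partial M}v,\qquad\text{where }u_{\nu\nu}=\nabla^2u(\nu,\nu).
\end{equation}

\begin{lemma}\label{L:identity}
For every solution $u$ and every test function $\zeta$,
\begin{equation}\label{E:bilinear}
Q_u(Xu,\zeta)=\ep\int_M\Big(K(\nabla u,\nabla\zeta)+\zeta\langle\nabla\Div X,\nabla u\rangle\Big)+\ep\int_{\partial M}\zeta\big(fu_{\nu\nu}-\langle\nabla f,\nabla v\rangle\big).
\end{equation}
Moreover,
\begin{equation}\label{E:quadratic}
\Big|Q_u(Xu)-\ep\int_Mq_X(\nabla u)\Big|\leq C(X)\int_{\spt f}e(u)\,d\Hcal^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
The formula for the variation of the Laplacian under a change of metric gives
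\[
\Delta(Xu)=X(\Delta u)+\Div(K\nabla u)-\langle\nabla\Div X,\nabla u\rangle .
\]
Also $\ep^2X(\Delta u)=W''(u)Xu$. Integration by parts yields the interior integral in \eqref{E:bilinear}, and the boundary integrand is $\ep\zeta$ times
\[
\partial_\nu(Xu)-K(\nabla u,\nu)=\nabla^2u(X,\nu)-\langle\nabla_{\nabla u}X,\nu\rangle .
\]
Differentiating $\partial_\nu u=0$ and $\langle X,\nu\rangle=f$ along $\partial M$, we find
\[
\nabla^2u(X,\nu)=fu_{\nu\nu}-\sff(X^\top,\nabla v),\qquad\langle\nabla_{\nabla u}X,\nu\rangle=\langle\nabla f,\nabla v\rangle-\sff(X^\top,\nabla v).
\]
This proves \eqref{E:bilinear}.

Now take $\zeta=Xu$, so that $\nabla\zeta=\nabla_X\nabla u+(\nabla X)^*\nabla u$. We have
\[
2K(\nabla u,\nabla_X\nabla u)=X\big(K(\nabla u,\nabla u)\big)-(\nabla_XK)(\nabla u,\nabla u).
\]
One more integration by parts gives
\[
Q_u(Xu)-\ep\int_Mq_X(\nabla u)=\ep\int_{\partial M}\Big(\tfrac f2K(\nabla v,\nabla v)-(X^\top v)\langle\nabla f,\nabla v\rangle+(Yv)\,u_{\nu\nu}\Big),
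\]
where $Y=fX^\top$. The first two terms are bounded as claimed. By \eqref{E:unn}, the third equals
\[
\int_{\partial M}\ep\langle\nabla_{\nabla v}Y,\nabla v\rangle-e(u)\Div_{\partial M}Y,
\]
which satisfies the same bound.
\end{proof}

\begin{lemma}\label{L:extension}
Let $\Gamma$ be a free boundary minimal hypersurface and let $F\subset\Gamma$ be compact. There is a linear map extending each smooth normal field $\phi$ supported in $F$ to a vector field $X$ such that $X$ is supported in a prescribed neighbourhood of $F$, is tangent to $\partial M$ near $\partial\Gamma$, and satisfies $\int_\Gamma q_X(N)\,d\Hcal^{n-1}=\Jcal(\phi)$.
\end{lemma}

\begin{proof}
Near $F$, extend the normal line of $\Gamma$ to a unit line field $\pm\tN$ tangent to $\partial M$ near $\partial\Gamma$. This is possible locally because $N\perp\nu$ on $\partial\Gamma$, and the local choices can be patched with a partition of unity. The flow of $\tN$ gives coordinates $(y,t)$ with $y\in\Gamma$. If $\phi=\varphi N$, set
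\[
X=\chi(t/t_0)\,\varphi(y)\,\tN
\]
with $t_0$ small. This does not depend on the local choice of sign.

On $\Gamma$, the vector $T=\nabla_NX$ is tangent to $\Gamma$. Moreover $\Div X=0$, $(\nabla X)^*N=\nabla^\Gamma\varphi$, and $K(N,\cdot)=\langle T+\nabla^\Gamma\varphi,\cdot\rangle$. For an orthonormal frame $e_a$ of $\Gamma$ we therefore have
\[
q_X(N)=\langle T+\nabla^\Gamma\varphi,\nabla^\Gamma\varphi\rangle+\varphi\sum_a\langle\nabla^2_{N,e_a}X,e_a\rangle .
\]
Commuting the derivatives shows that the sum equals $\Div_\Gamma T-(|B_\Gamma|^2+\Ric(N,N))\varphi$. Hence
\[
q_X(N)=|\nabla^\Gamma\varphi|^2-\big(|B_\Gamma|^2+\Ric(N,N)\big)\varphi^2+\Div_\Gamma(\varphi T).
\]
Along $\partial\Gamma$ the conormal is $\nu$. Differentiating $\langle X,\nu\rangle=0$ in the direction $N$ gives $\langle T,\nu\rangle=-\varphi\,\sff(N,N)$. The divergence theorem finishes the proof.
\end{proof}

\begin{proposition}\label{P:index}
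On the regular set $\Sigma$ of $V$, the index of $\Jcal$ is at most $I$. If $B$ is a stability ball, then $\Jcal\geq0$ on $\Sigma\cap B$. Both statements hold for normal fields and for functions.
\end{proposition}

\begin{proof}
Given a normal field $\phi$, extend $\theta^{-1/2}\phi$ by Lemma \ref{L:extension} to a field $X$ whose support misses $\Scal$. Then $\spt f$ misses $\partial\Sigma$, so $\sigma(\spt f)=0$. By \eqref{E:quadratic} and varifold convergence,
\[
Q_{u_i}(Xu_i)\to h_0\int q_X(N)\,d\|V\|=h_0\Jcal(\phi).
\]
The map $\phi\mapsto Xu_i$ is linear. So if $\Jcal$ is negative definite on a finite-dimensional space, then for large $i$ the form $Q_{u_i}$ is negative definite on a space of the same dimension. This proves the index bound.

The same limit gives $\Jcal\geq0$ on $\Sigma\cap B\setminus\{x\}$, where $x$ is the centre of $B$. A point has zero capacity in dimension $n-1\geq2$, so it can be put back.

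If $\phi$ is a function, the field $X=\chi(t/t_0)\theta^{-1/2}\phi\,\tN$ is defined only up to sign. We use the test function $\chi(t/t_0)\theta^{-1/2}\phi\,|\tN u_i|$, which is linear in $\phi$. Its square and the square of its gradient agree almost everywhere with those of $Xu_i$. The proofs of \eqref{E:quadratic} and Lemma \ref{L:extension} only apply the divergence theorem to expressions quadratic in $X$, so they remain valid.
\end{proof}

\subsection{Vanishing of the boundary energy}

\begin{proposition}\label{P:boundary-energy}
Let $O$ be a relatively open subset of a collar of $\partial M$ in which the $u_i$ are stable. Suppose that $|\langle N_S,\nabla d\rangle|>\frac12$ for $V$-almost every $(z,S)$ with $z\in O$. Then $\sigma(O)=0$.
\end{proposition}

\begin{proof}
Fix $\psi\in C_c^\infty(O)$ with $\psi\geq0$. We omit the index $i$.

\step{Step 1: The gradient term.}
Consider the Lipschitz vector field
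\[
Y=\ep\,\psi\,|\nabla u|^2\,\chi\big(4\langle N_u,\nabla d\rangle\big)\big(\nabla d-\langle N_u,\nabla d\rangle N_u\big),
\]
extended by zero at the critical points of $u$. On $\partial M$ we have $\langle Y,\nu\rangle=-\ep\psi|\nabla v|^2$. Since $Y$ is tangent to the level sets, $|\Div Y|\leq C\ep|\nabla u|^2(1+|\Acal_u|)$. Moreover $\Div Y=0$ almost everywhere outside
\[
F=\spt\psi\cap\{|\langle N_u,\nabla d\rangle|\leq\tfrac12\}.
\]
The hypothesis and varifold convergence give $\mu_u(F)\to0$. By \eqref{E:SZ} and the Cauchy-Schwarz inequality,
\begin{equation}\label{E:gradient-part}
\int_{\partial M}\psi\,\ep|\nabla v|^2\leq C\mu_u(F)^{1/2}\to0 .
\end{equation}

\step{Step 2: An estimate for $W'(v)$.}
Take $X=-\psi\nabla d$, so that $f=\psi$. By \eqref{E:quadratic} and \eqref{E:trace}, $Q_u(Xu)\leq C$. Define
\[
\zeta=\big(\psi W'(v)\big)\circ\pi\cdot\chi(d/\ep),
\]
which is supported in $O$ for small $\ep$. On the range allowed by (A2) we have $(W')^2\leq CW$. Hence
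\[
\int_M\ep|\nabla\zeta|^2+\frac{\zeta^2}\ep\leq C\ep\int_{\partial M\cap\spt\psi}e(u)\leq C\ep .
\]
In particular $Q_u(\zeta)\leq C\ep$. The form $Q_u$ is non-negative on functions supported in $O$, so
\[
|Q_u(Xu,\zeta)|\leq Q_u(Xu)^{1/2}Q_u(\zeta)^{1/2}\leq C\ep^{1/2}.
\]
In \eqref{E:bilinear}, the interior integral is $O(\ep^{1/2})$ and the boundary term containing $\nabla f$ is $O(\ep)$. Using \eqref{E:unn} for the remaining term, we obtain
\[
\int_{\partial M}\psi^2W'(v)\Big(\frac{W'(v)}\ep-\ep\Delta_{\partial M}v\Big)=O(\ep^{1/2}).
\]
Integrating by parts and using \eqref{E:gradient-part} gives
\begin{equation}\label{E:Wprime}
\int_{\partial M}\psi^2\,\frac{W'(v)^2}\ep\leq C\int_{\partial M}\psi^2\ep|\nabla v|^2+C\ep^{1/2}\to0 .
\end{equation}

\step{Step 3: The values near $\gamma$.}
Let $F_1\subset O\cap\partial M$ be compact. We claim that there is $c>0$ such that, for large $i$,
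\begin{equation}\label{E:gamma}
y\in F_1,\quad|v(y)-\gamma|\leq c\qquad\Longrightarrow\qquad\int_{\partial M\cap B_\ep(y)}W'(v)^2\geq c\,\ep^{n-1}.
\end{equation}
If not, rescale by $\ep$ around a sequence of counterexamples. By elliptic estimates, a subsequence converges in $C^2_{loc}$ to a stable Neumann solution $U$ of $\Delta U=W'(U)$ on the closed half-space. It satisfies $U(0)=\gamma$, and $W'(U)=0$ on the unit disc of the boundary. Thus $U=\gamma$ and $\partial_nU=0$ on that disc, and unique continuation gives $U\equiv\gamma$. This solution is unstable because $W''(\gamma)<0$. The claim follows.

Let $F_2\subset O\cap\partial M$ be a compact neighbourhood of $F_1$ in $\partial M$. Integrating \eqref{E:gamma} in $y$ gives
\[
\Hcal^{n-1}(F_1\cap\{|v-\gamma|\leq c\})\leq C\int_{F_2}W'(v)^2.
\]
Where $|v-\gamma|\geq c$ we have $W(v)\leq CW'(v)^2$. Therefore $\int_{F_1}W(v)/\ep\to0$ by \eqref{E:Wprime}. Together with \eqref{E:gradient-part}, this shows that $\sigma(O)=0$.
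\end{proof}

\begin{remark}\label{R:gap}
The proof of \cite[Theorem 1.2(3)]{LPS26} appears to use stability only through the $L^2$ bound \eqref{E:SZ}. That bound cannot suffice. For the radial solutions of \cite{MNW07}, $\Acal_u$ is bounded near the boundary, yet $\delta V$ is non-zero and absolutely continuous with respect to $\|V\|$. The delicate point is the limit of a term $\int\xi(u)\Div\widetilde X$ in which $\widetilde X$ depends on $N_u$, so that its divergence need not be bounded. Steps 2 and 3 supply the additional input, and Theorem \ref{T:main}(3) confirms the assertion.
\end{remark}

\section{Blow-up limits}\label{S:blowups}

\subsection{Blow-ups and their doubles}
Write $V_{y,r}=(\eta_{y,r})_\sharp V$. A \emph{blow-up at $x$} is a limit $Z=\lim V_{y_k,r_k}$, with $y_k\to x$ and $r_k\to0$, of one of two kinds. In a \emph{boundary blow-up} all $y_k$ lie in $\partial M$. In an \emph{interior blow-up}, $\dist(y_k,\partial M)/r_k\to\infty$. Tangent cones are the special case $y_k=x$.

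By \eqref{E:sigma}, \eqref{E:density} and Allard's compactness theorem \cite{All72} in $\R^L$, every such sequence has a convergent subsequence. The supports converge locally in the Hausdorff sense. The limit $Z$ is an integral varifold in $T_x\tM\cong\R^n$, and $\|Z\|(B_R)\leq\Lambda R^{n-1}$ for all balls, with $\Lambda$ locally uniform in $x$.

An interior blow-up is stationary, and we put $\hZ=Z$. A boundary blow-up is supported in $\{x_n\geq0\}$ and is free boundary stationary. In that case we call $\Pi=\{x_n=0\}$ the \emph{mirror}, and let $\hZ$ be the sum of $Z$ and its reflection in $\Pi$. Then $\hZ$ is stationary in $\R^n$. By a diagonal argument, every tangent cone of $\hZ$ is, up to reflection, of the form $\widehat{Z'}$ for another blow-up $Z'$ at $x$.

The same limit $Z$ is obtained by rescaling in Fermi coordinates at $x$, or in normal coordinates if $x\notin\partial M$. Choose $i=i(k)$ large in the subsequence of Lemma \ref{L:ball}, and let $w_k(z)=u_i(y_k+r_kz)$. The $w_k$ are solutions with parameters $\ep'_k\to0$, for metrics $g_k$ converging smoothly on compact sets to the Euclidean metric. If $i(k)$ grows fast enough, they have the following properties.
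\begin{itemize}
\item[(B1)] $V^{w_k}\to Z$, and $\xi(w_k)\to0$ in $L^1_{loc}$.
\item[(B2)] There is a point $p$, lying on $\Pi$ in the boundary case, such that on any bounded open set whose closure misses $p$, $w_k$ is stable for large $k$.
\item[(B3)] In the boundary case $\partial_nw_k=0$ on $\Pi$, so the even extension of $w_k$ is $C^2$.
\end{itemize}
In (B2), $p$ is the limit of the rescaled positions of $x$, and is arbitrary if these tend to infinity.

\subsection{Excluding classical cones}
The next lemma is purely Euclidean. For a $C^2$ function $v_k$, write $N_k=Dv_k/|Dv_k|$ and $m_k=G(v_k)|Dv_k|\,\Hcal^n$.

\begin{lemma}\label{L:slicing}
Let $v_k$ be uniformly bounded $C^2$ functions on $B_3\subset\R^2\times\R^{n-2}$. Suppose that the varifolds with weight $m_k$ and tangent plane $N_k^\perp$ converge to a finite sum $\sum_j\theta_j|\ell_j\times\R^{n-2}|$, where $\theta_j>0$ and the $\ell_j$ are distinct rays from the origin of $\R^2$. If $\int|DN_k|\,dm_k\to0$, then all the rays lie on one line.
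\end{lemma}

\begin{proof}
Write points as $(y,z)$, and let $D$ and $D'$ be the open unit balls of the two factors. Fix a small $\alpha>0$.

\step{Step 1: Each ray is seen by most slices.}
Let $\ell$ be one of the rays, and rotate $\R^2$ so that $\ell$ points along $e_1$. Choose a smooth $\psi:\R^2\to[0,1]$ supported in $B_\alpha(e_1/2)$ with $\psi(e_1/2)=1$. Choose a smooth even $h:S^{n-1}\to[0,1]$ supported within distance $\alpha$ of $\pm e_2$ with $h(e_2)=1$. Set
\[
a_k(z)=\int_D\psi(y)\,G(v_k)\,h(N_k)\,|\partial_2v_k|\,dy .
\]
By varifold convergence, $a_k$ converges weakly to a positive constant $a$.

Put $\tilde h=h(N_k)\operatorname{sign}\partial_2v_k$, which is a smooth function of $N_k$. The products $\tilde h\,\partial_jv_k$, extended by zero at critical points, are locally Lipschitz. If $\partial_l$ is a derivative in $z$, then almost everywhere
\[
\partial_l\big(\psi G\tilde h\,\partial_2v_k\big)-\partial_2\big(\psi G\tilde h\,\partial_lv_k\big)=G\psi\big(\partial_l\tilde h\,\partial_2v_k-\partial_2\tilde h\,\partial_lv_k\big)-G\,\partial_2\psi\,\tilde h\,\partial_lv_k ,
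\]
where $G=G(v_k)$. The second term on the left integrates to zero over $D$. Thus
\[
\int_{D'}|Da_k|\leq C\int_{D\times D'}(1+|DN_k|)\,dm_k\leq C.
\]
By compactness in $BV$, $a_k\to a$ in $L^1(D')$.

\step{Step 2: Most slices contain an almost straight level curve along each ray.}
By Sard's theorem, for each $z$ almost every $t$ is a regular value of $v_k(\cdot,z)$. Let $\Gamma_k(t,z)=\{y\in D:v_k(y,z)=t\}$, with curvature $\kappa$, and put
\[
\tau_k(z)=\int_\R G(t)\int_{\Gamma_k(t,z)}|\kappa|\,ds\,dt .
\]
For a unit tangent $T$ of the curve we have $|D_yv_k||\kappa|=|D^2v_k(T,T)|\leq|Dv_k||DN_k|$. So the coarea formula gives $\int_{D'}\tau_k\leq\int|DN_k|\,dm_k\to0$. Hence we can choose $z_k$ such that $\tau_k(z_k)\to0$ and $a_k(z_k)\geq a/2$, simultaneously for all the rays.

A curve in $D$ with total curvature $\tau$ has length at most $2+\tau$, as one sees by differentiating $\langle y,T\rangle$ along it. The coarea formula also gives
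\[
a_k(z_k)\leq\int_\R G(t)\,\Hcal^1\big(\Gamma_k(t,z_k)\cap\{\psi h(N_k)\neq0\}\big)\,dt .
\]
The components with total curvature greater than $\alpha$ contribute at most $(1+2/\alpha)\tau_k(z_k)$ to this integral. Therefore, for large $k$, some component $\Gamma_\ell$ of a regular level set has total curvature at most $\alpha$ and meets $\{\psi h(N_k)\neq0\}$.

This component is not closed, so both of its ends lie on $\partial D$. It passes within $\alpha$ of $e_1/2$, and all its tangent lines are within $C\alpha$ of the $e_1$-axis. So it crosses $D$ within distance $C\alpha$ of the diameter containing $\ell$.

\step{Step 3: Conclusion.}
Suppose that two rays $\ell$ and $\ell'$ do not lie on one line. For small $\alpha$ the ends of $\Gamma_\ell$ and $\Gamma_{\ell'}$ alternate on $\partial D$, so the two curves intersect. They are then components of the same regular level set, and must coincide. This is impossible because their directions differ.
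\end{proof}

\begin{proposition}\label{P:class}
For every blow-up $Z$ we have $\hZ\in\Wcl(\R^n)$. If $B$ is a stability ball, then $V\in\Wcl(B\cap M\setminus\partial M)$.
\end{proposition}

\begin{proof}
\emph{Step 1: No $\hZ$ is a classical cone.}
Suppose otherwise. Let $v_k$ be $w_k$, extended evenly in the boundary case. By (B1), the varifolds in Lemma \ref{L:slicing} converge to $h_0\hZ$. On compact sets we have $|DN_k|\leq C(1+|\Acal_{w_k}|)$. By (B2), \eqref{E:trace} and \eqref{E:SZ}, a subsequence of the measures $\ep'_k|Dv_k|^2|DN_k|^2\Hcal^n$ converges to a Radon measure $\lambda$ on $\R^n\setminus\{p\}$.

Fix a closed $(n-2)$-disc in the spine that misses $p$. For small $r$ it contains at least $cr^{2-n}$ points whose closed $3r$-balls are disjoint. One of these points, $q$, satisfies $\lambda(\overline{B_{3r}(q)})\leq Cr^{n-2}$. The Cauchy-Schwarz inequality gives
\[
\limsup_k\ r^{2-n}\int_{B_{3r}(q)}|DN_k|\,dm_k\leq Cr^{2-n}\,r^{\frac{n-2}2}\,r^{\frac{n-1}2}=Cr^{1/2}.
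\]
The cone is invariant under $\eta_{q,r}$. So, as $r\to0$, a diagonal sequence of the functions $v_k(q+r\,\cdot)$ satisfies the hypotheses of Lemma \ref{L:slicing}. Three distinct rays cannot lie on one line, and we have a contradiction.

Consequently no $\hZ$ has a classical tangent cone, and $V$ has none at interior points of $M$. With Proposition \ref{P:index}, this proves the assertion about $V$.

\step{Step 2: The regular part of $\hZ$ is stable.}
Consider a boundary blow-up. The interior case is the same with the mirror omitted. At a point of $\reg\hZ\cap\Pi$ the tangent plane is invariant under reflection, so it is either $\Pi$ or orthogonal to $\Pi$. In the first case $\reg\hZ$ is locally the graph over $\Pi$ of a function equal to its own negative, and so coincides with $\Pi$. Such points form components of $\reg\hZ$ that are flat, hence stable.

Let $\Gamma$ be the part of the remaining components that lies in $\{x_n\geq0\}$. It is a free boundary minimal hypersurface with empty touching set, and near $\Gamma$ the varifold $Z$ is a locally constant multiple $\theta_Z$ of $|\Gamma|$. Let $\phi$ be a normal field with compact support in $\Gamma\setminus\{p\}$. By Lemma \ref{L:extension}, $\theta_Z^{-1/2}\phi$ extends to a field $X$ that is tangent to $\Pi$ and whose support misses $p$ and $\spt\|Z\|\setminus\Gamma$. For this field the right-hand side of \eqref{E:quadratic} vanishes. By (B1) and (B2),
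\[
0\leq Q_{w_k}(Xw_k)\to h_0\Jcal(\phi).
\]
The point $p$ has zero capacity, so $\Gamma$ is stable. Its Jacobi form has no boundary term because $\Pi$ is flat. Adding the inequalities for $\Gamma$ and its reflection proves the claim.
\end{proof}

\section{Regularity at the boundary}\label{S:regularity}

\subsection{Persistence of flatness}
For $y\in\partial M$, let $\Pcal^\parallel_y=\{T_y\partial M\}$, and let $\Pcal^\perp_y$ be the set of hyperplanes of $T_y\tM$ containing $\nu(y)$. For $*\in\{\parallel,\perp\}$ define the tilt-excess
\[
\Ex^*(y,r)=\min_{P\in\Pcal^*_y}\int\chi(|z|)\,|S-P|^2\,dV_{y,r}(z,S).
\]
It is continuous in $r$. For a boundary blow-up $Z$ at $x$, define $\Ex^*(Z,R)$ in the same way from $(\eta_{0,R})_\sharp Z$ and $\Pcal^*_x$. If $V_{y_k,r_k}\to Z$, then $\Ex^*(y_k,Rr_k)\to\Ex^*(Z,R)$.

We call $Z$ \emph{flat of type $*$} if $\hZ$ is a finite, possibly empty, sum of hyperplanes parallel to a single $P\in\Pcal^*_x$. In that case $\Ex^*(Z,R)=0$ for all $R$.

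\begin{lemma}[Liouville theorem]\label{L:Liouville}
There is $\delta_0=\delta_0(n,\Lambda)>0$ such that a boundary blow-up $Z$ with $\Ex^*(Z,R)\leq\delta_0$ for all $R\geq1$ is flat of type $*$.
\end{lemma}

\begin{proof}
Suppose that $Y\in\Wcl(\R^n)$ satisfies $\|Y\|(B_2)\leq2^n\Lambda$ and $\int_{|z|<1}|S-P|^2\,dY\leq2\delta_0$ for some hyperplane $P$. If $\delta_0$ is small, then $Y$ is regular in $B_{1/2}$ and its second fundamental form there is at most $1$. Indeed, a sequence of counterexamples with $\delta_0\to0$ would converge in $B_1$ to a sum of parallel discs, contrary to Theorem \ref{T:Wic}(b).

By Proposition \ref{P:class}, this applies to $(\eta_{0,R})_\sharp\hZ$ for every $R\geq1$. Letting $R\to\infty$ shows that $\hZ$ is smooth and totally geodesic. It is therefore a sum of parallel hyperplanes, and the sum is finite by the mass bound.

If $Z\neq0$, their common direction $P'$ is invariant under reflection, so it belongs to $\Pcal^\parallel_x\cup\Pcal^\perp_x$. Also
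\[
\delta_0\geq\lim_{R\to\infty}\Ex^*(Z,R)\geq c(n)\dist(P',\Pcal^*_x)^2 .
\]
The two families are a positive distance apart, so $P'\in\Pcal^*_x$ if $\delta_0$ is small.
\end{proof}

\begin{proposition}\label{P:persistence}
Let $x_k\in\partial M$, $x_k\to x$ and $\rho_k\to0$. Suppose that $V_{x_k,\rho_k}$ converges to a blow-up that is flat of type $*$. Then the following hold for large $k$.
\begin{itemize}
\item[(a)] Every tangent cone of $V$ at a point of $\partial M\cap B_{\rho_k}(x_k)$ is flat of type $*$.
\item[(b)] Every point $z\in\spt\|V\|\cap B_{\rho_k/4}(x_k)\setminus\partial M$ is regular. Moreover, $\dist(T_z\Sigma,\Pcal^*_{\pi(z)})\to0$ as $k\to\infty$, uniformly over these points.
\end{itemize}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{E:all-scales}
\sup\big\{\Ex^*(y,s):y\in\partial M\cap B_{\rho_k}(x_k),\ 0<s\leq\rho_k\big\}\to0 .
\end{equation}
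By hypothesis this holds if $s$ is restricted to $[\lambda\rho_k,\rho_k]$, for any fixed $\lambda>0$. If \eqref{E:all-scales} fails, then along a subsequence there are $\delta\in(0,\delta_0]$ and admissible pairs $(y_k,s_k)$ with $\Ex^*(y_k,s_k)>\delta$.

Let $r_k$ be the largest radius in $(s_k,\rho_k)$ with $\Ex^*(y_k,r_k)=\delta$. Then $r_k/\rho_k\to0$. A subsequential limit $Z$ of $V_{y_k,r_k}$ satisfies $\Ex^*(Z,1)=\delta$ and $\Ex^*(Z,R)\leq\delta$ for all $R\geq1$. By Lemma \ref{L:Liouville}, $\Ex^*(Z,1)=0$. This contradiction proves \eqref{E:all-scales}.

Part (a) follows from \eqref{E:all-scales} and Lemma \ref{L:Liouville}. For (b), take any sequence $z_k$ of points as in the statement, and put $y_k=\pi(z_k)$ and $s_k=2d(z_k)$. By \eqref{E:all-scales}, every subsequential limit $Z$ of $V_{y_k,s_k}$ has $\Ex^*(Z,1)=0$. Near $e_n/2$, which is the limit of the rescaled points $z_k$, it is therefore a multiple of a hyperplane parallel to some $P\in\Pcal^*_x$. The rescaled varifolds belong to $\Wcl$ near that point by Proposition \ref{P:class}. Theorem \ref{T:Wic}(b) now gives both assertions.
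\end{proof}

We say that $x\in\spt\|V\|\cap\partial M$ is a \emph{point of type $*$} if some tangent cone at $x$ is flat of type $*$. Taking $x_k=x$ gives the following.

\begin{corollary}\label{C:near}
A point $x$ of type $*$ has a stability ball $B$ in which all tangent cones at boundary points are flat of type $*$ and all points of $\spt\|V\|\setminus\partial M$ are regular. As such an interior point $z$ tends to $x$, $|\langle N(z),\nabla d\rangle|$ tends to $1$ if $x$ is of type $\parallel$, and to $0$ if $x$ is of type $\perp$.
\end{corollary}

Since $V$ is rectifiable, its approximate tangent plane at $\|V\|$-almost every $y\in\partial M$ is $T_y\partial M$. We use this in both of the next two proofs.

\subsection{Points of parallel type}

\begin{proposition}\label{P:parallel}
Every point of type $\parallel$ is regular.
\end{proposition}

\begin{proof}
Let $x$ be such a point and let $B$ be the ball of Corollary \ref{C:near}. After shrinking $B$, we have $|\langle N_S,\nabla d\rangle|>\frac12$ $V$-almost everywhere over $B$. Apply Proposition \ref{P:boundary-energy} along the subsequence of Lemma \ref{L:ball}, on relatively compact subsets of $M\cap B\setminus\{x\}$. This gives $\sigma(B\setminus\{x\})=0$, and $\sigma(\{x\})=0$ by \eqref{E:density}.

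By \eqref{E:sigma}, $V$ is stationary in the open set $B\subset\tM$. Its regular part there is stable by Proposition \ref{P:index}, and all its tangent cones in $B$ are hyperplanes with multiplicity. Thus $V\in\Wcl(B)$. Theorem \ref{T:Wic}(b), applied to the rescalings at $x$, shows that $x$ is regular.
\end{proof}

\subsection{Points of orthogonal type}

\begin{proposition}\label{P:orthogonal}
Every point of type $\perp$ is regular.
\end{proposition}

\begin{proof}
Let $x$ be such a point, let $B$ be the ball of Corollary \ref{C:near}, and put $\Sigma^\circ=\spt\|V\|\cap B\setminus\partial M$. No tangent cone at a point $y\in B\cap\partial M$ is a positive multiple of $T_y\partial M$. Hence $\|V\|(B\cap\partial M)=0$.

Applying Corollary \ref{C:near} at every point of $\spt\|V\|\cap B\cap\partial M$, we see that
\begin{equation}\label{E:angle}
|\langle N,\nabla d\rangle|\to0\quad\text{on }\Sigma^\circ\text{ as }d\to0,\text{ locally uniformly in }B.
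\end{equation}
We shrink $B$ so that $|\nabla^\Sigma d|\geq\frac12$ on $\Sigma^\circ$.

\step{Step 1: Every union of components is free boundary stationary.}
Let $B'\subset B$ be a ball and let $\Gamma$ be a union of components of $\Sigma^\circ\cap B'$. Put $\eta=1-\chi$. Since $\Gamma$ is minimal and properly embedded in $B'\setminus\partial M$, for every vector field $X$ with compact support in $B'$ we have
\begin{equation}\label{E:cut}
\int_\Gamma\eta(d/t)\Div_\Gamma X=-\frac1t\int_\Gamma\eta'(d/t)\langle\nabla^\Sigma d,X\rangle .
\end{equation}
The choice $X=\psi\nabla d$ with $\psi\geq0$ shows that $t^{-1}\int_\Gamma\psi\,\eta'(d/t)$ stays bounded as $t\to0$. If $X$ is tangent to $\partial M$, then by \eqref{E:angle}
\[
\langle\nabla^\Sigma d,X\rangle=\langle\nabla d,X\rangle-\langle\nabla d,N\rangle\langle N,X\rangle\to0
\]
uniformly as $d\to0$. Letting $t\to0$ in \eqref{E:cut} gives $\int_\Gamma\Div_\Gamma X=0$. So $|\Gamma|$ is free boundary stationary in $B'$.

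\step{Step 2: Separating the sheets.}
Choose Fermi coordinates and $\rho_k\to0$ such that $V_{x,\rho_k}\to m|P_+|$, where $P_+=\{x_1=0,\ x_n\geq0\}$. Let $\Sigma_k$ be $\Sigma^\circ$ in the coordinates rescaled by $\rho_k$, and let
\[
\Omega_\tau=\{|x_j|<3\text{ for }j<n,\ \ \tau<x_n<2\}.
\]
Fix $\tau\in(0,1)$. By Theorem \ref{T:Wic}(b), for large $k$ the set $\Sigma_k\cap\Omega_\tau$ is a union of disjoint graphs converging smoothly to $P_+$. After passing to a subsequence, their number is a constant $q\leq m$.

By \eqref{E:angle}, the vector field $\nabla^{\Sigma_k}x_n/|\nabla^{\Sigma_k}x_n|^2$ on $\Sigma_k\cap\Omega_0$ converges uniformly to $e_n$. Along its integral curves $x_n$ increases at unit speed. Let $B_k'$ be the rescaled copy of $B_{\rho_k}(x)$. For large $k$, every integral curve starting in $\Sigma_k\cap B'_k$ reaches $\{x_n=\frac32\}$ inside $\Omega_0$, and arrives on exactly one of the $q$ graphs.

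Let $\Gamma_{k,j}$ be the set of starting points whose curves arrive on the $j$-th graph. These sets are disjoint and open, and they cover $\Sigma_k\cap B'_k$. So each of them is a union of components.

For fixed $\tau$ and large $k$, $\Gamma_{k,j}\cap\Omega_\tau$ is the part of the $j$-th graph that lies in $B_k'$. By varifold convergence, the area of $\Sigma_k\cap B_k'\cap\{x_n\leq\tau\}$ is at most $C\tau+o(1)$. Letting $k\to\infty$ and then $\tau\to0$, we conclude that the area of $\Gamma_{k,j}$ tends to $\omega_{n-1}/2$.

Fix a large $k$ and return to the original scale. By Step 1 and Theorem \ref{T:GJ}, each $\overline{\Gamma_{k,j}}$ that contains $x$ is, near $x$, a free boundary minimal hypersurface with $x$ in its boundary.

\step{Step 3: Only one sheet reaches $x$.}
At least one of the sets $\overline{\Gamma_{k,j}}$ contains $x$, because $\|V\|(B\cap\partial M)=0$. The tangent half-plane at $x$ of any such sheet lies in the support of the tangent cone, so it equals $P_+$.

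If there were two such sheets, they would be graphs of smooth functions $f_1,f_2$ over a half-ball in $P_+$, and we could assume $f_1<f_2$ for $x_n>0$. The difference solves a linear uniformly elliptic equation and vanishes at the origin together with its gradient. This contradicts Hopf's lemma. So $\spt\|V\|$ is a single sheet near $x$, and the multiplicity is constant by the constancy theorem.
\end{proof}

\subsection{Proof of the main results}

\begin{lemma}\label{L:usc}
Let $x\in\partial M$ and let $\bC=\lim V_{x,r_k}$ be a tangent cone. If $z_k\in\Scal$ and $\eta_{x,r_k}(z_k)\to p$, then $p\in\sing\widehat\bC$.
\end{lemma}

\begin{proof}
By \eqref{E:density}, $p\in\spt\|\bC\|$. Suppose that $p$ is a regular point of $\widehat\bC$, and let $\rho_k=\lambda_kr_k$ with $\lambda_k\to0$ sufficiently slowly.

If $p\notin\Pi$, then $V_{z_k,\rho_k}$ converges to a multiple of a hyperplane. By Proposition \ref{P:class} and Theorem \ref{T:Wic}(b), $z_k$ is regular for large $k$.

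If $p\in\Pi$, put $x_k=\pi(z_k)$. Then $d(z_k)/\rho_k\to0$, and $V_{x_k,\rho_k}$ converges to the tangent cone of $\bC$ at $p$. The double of this cone is a multiple of a hyperplane invariant under reflection, so the cone is flat of one of the two types. If $z_k\notin\partial M$, then $z_k$ is regular for large $k$ by Proposition \ref{P:persistence}(b). If $z_k\in\partial M$, the same holds by Proposition \ref{P:persistence}(a) together with Propositions \ref{P:parallel} and \ref{P:orthogonal}.

In every case we contradict $z_k\in\Scal$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{Part (1).} In the interior of $M$ the assertion follows from Proposition \ref{P:class} and Theorem \ref{T:Wic}(a). These two results also apply to the double $\widehat\bC$ of any tangent cone at a point $x\in\partial M$.

If $n\leq7$, then $\sing\widehat\bC=\emptyset$, and Lemma \ref{L:usc} with $z_k=x$ shows that $x\notin\Scal$. If $n=8$, then $\sing\widehat\bC$ is discrete and invariant under dilations, so it is contained in $\{0\}$. Lemma \ref{L:usc} with $r_k=|z_k-x|$ shows that $x$ is not an accumulation point of $\Scal$.

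In general we use Federer's argument \cite{Fed70}. Suppose that $\Hcal^s(\Scal\cap\partial M)>0$. Then there are $x\in\partial M$, $c>0$ and $r_k\to0$ with
\[
\Hcal^s_\infty(\Scal\cap B_{r_k}(x))\geq c\,r_k^s .
\]
Pass to a tangent cone $\bC$ along a subsequence. By Lemma \ref{L:usc}, any open cover of $\sing\widehat\bC\cap\overline{B_1}$ covers the rescaled sets $\eta_{x,r_k}(\Scal\cap B_{r_k}(x))$ for large $k$. Hence $\Hcal^s(\sing\widehat\bC)>0$, and so $s\leq n-8$.

\vspace{1ex}\noindent\emph{Part (2).} This is Proposition \ref{P:index}.

\vspace{1ex}\noindent\emph{Part (3).} Since $\Hcal^{n-2}(\Scal)=0$, \eqref{E:density} gives $\sigma(\Scal)=0$. Thus $\|\delta V\|=\sigma=\theta\Hcal^{n-2}\mres\partial\Sigma$.

Let $\lambda$ be a subsequential limit of $|\xi(u_i)|\Hcal^{n-1}\mres\partial M$. Then $\lambda\leq h_0\sigma$, so $\lambda$ is concentrated on $\partial\Sigma$ and has no atoms. Fix $x\in\partial\Sigma$ and pass to a further subsequence as in Lemma \ref{L:ball}. It suffices to prove that $\lambda(\psi)=0$ for smooth $\psi\geq0$ supported in a small punctured ball about $x$.

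Apply the divergence theorem to the Lipschitz field
\[
\psi\,\chi(d/t)\,G(u)|\nabla u|\,\big(\nabla d-\langle N_u,\nabla d\rangle N_u\big).
\]
This gives
\[
\int_{\partial M}\psi\,G(u)|\nabla u|=-\frac1t\int_M\psi\,\chi'(d/t)\big(1-\langle N_u,\nabla d\rangle^2\big)G(u)|\nabla u|+R,
\]
where
\[
|R|\leq C\int_{\spt\psi\cap\{d\leq2t\}}(1+|\Acal_u|)\,G(u)|\nabla u| .
\]
By \eqref{E:SZ}, $\limsup_i|R|\leq C\|V\|(\spt\psi\cap\{d\leq2t\})^{1/2}\leq Ct^{1/2}$. As $i\to\infty$ and then $t\to0$, the other term on the right tends to $h_0\int_{\partial\Sigma}\theta\psi=h_0\sigma(\psi)$. Therefore
\[
\int_{\partial M}\psi\big(e(u_i)-G(u_i)|\nabla u_i|\big)\to0 .
\]
Finally, $\xi(u)^2\leq2e(u)\big(e(u)-G(u)|\nabla u|\big)$. The Cauchy-Schwarz inequality gives $\lambda(\psi)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:minmax}]
Modify $W$ outside $[-2,2]$ so that $W''$ is bounded and remains positive and bounded away from zero there. Let $E_\ep(u)=\int_Me(u)$. Let $c_\ep$ be the infimum of $\max E_\ep$ over all paths from $-1$ to $1$ in $H^1(M)$. Embedding $M$ in a closed manifold and restricting the paths constructed in \cite{Gua18} gives $\limsup c_\ep<\infty$.

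For the lower bound, let $\Phi(s)=\int_0^sG$ on $[-1,1]$, extended by constants. Every path contains a function $u$ with $\int_M\Phi(u)=0$. By the Poincar\'e inequality,
\[
\int_M|\Phi(u)|\leq C\int_M|\nabla\Phi(u)|\leq CE_\ep(u).
\]
Since $|\Phi|+W$ has a positive lower bound and $\int_MW(u)\leq\ep E_\ep(u)$, we get $\liminf c_\ep>0$.

The functional $E_\ep$ is $C^2$, satisfies the Palais-Smale condition and has Fredholm Hessian. So it has a critical point of index at most one at level $c_\ep$ \cite[Chapter 10]{Gho93}. This solves \eqref{E:AC}, and it satisfies $|u|\leq1$ by the maximum principle. Theorem \ref{T:main} applies with $I=1$, and $h_0\|V\|(M)=\lim c_{\ep_i}>0$.
\end{proof}

\appendix

\section{Sharpness of the regularity theorem}\label{A:examples}

\begin{example}[Boundary singularities]
Liu, Wang and Wei \cite{LWW17} constructed an $O(4)\times O(4)$-invariant global minimizer $U$ of the Allen-Cahn energy in $\R^8$ whose nodal set is asymptotic to the Simons cone. The functions $U(x/\ep)$ are even in $x_8$. They therefore restrict to stable solutions of \eqref{E:AC} on $\{x_8\geq0\}$, with locally bounded energy. Their limit-interface is half of the Simons cone, which is singular at a boundary point. Taking products with $\R^{n-8}$ gives a boundary singular set of dimension $n-8$.
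\end{example}

\begin{example}[Arbitrary touching sets]
Let $\Gamma$ be a closed connected Riemannian $(n-1)$-manifold and let $F\subset\Gamma$ be any closed set. Choose a smooth $\varphi:\Gamma\to(-1,0]$ with zero set $F$, and a smooth $a:[-1,1]\to(0,\infty)$ with strict local minima at points $t_j\downarrow0$ of $(0,1)$. Let
\[
M=\{(y,t)\in\Gamma\times\R:\varphi(y)\leq t\leq1\},\qquad g=dt^2+a(t)^2g_\Gamma .
\]

We claim that $E_j=\{t>t_j\}$ is a strict $L^1$-local minimizer of the perimeter in $M$. Take a small interval $J$ centred at $t_j$, and put $b(t)=(a(t_j)/a(t))^{n-1}$, so that $b<1$ on $J\setminus\{t_j\}$. Let $E$ be $L^1$-close to $E_j$, with horizontal slices $E_t\subset\Gamma$. Let $\Gamma'$ be the set of $y$ such that the indicator of $E$ is constant on $\{y\}\times J$. Then $|\Gamma'|$ is small. Applying $\sqrt{\alpha^2+\beta^2}\geq b\alpha+\sqrt{1-b^2}\,\beta$ to the vertical and horizontal derivatives of the indicator gives
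\[
\operatorname{Per}(E)\geq a(t_j)^{n-1}|\Gamma\setminus\Gamma'|+\int_J\sqrt{1-b^2}\;a^{n-2}\operatorname{Per}_\Gamma(E_t)\,dt .
\]
For most $t\in J$, the slice $E_t$ differs from that of $E_j$ by a set of small measure. For $t>t_j$ this set contains the part of $\Gamma'$ where the indicator is $0$, and for $t<t_j$ the part where it is $1$. By the isoperimetric inequality on $\Gamma$, the last integral is at least $c|\Gamma'|^{(n-2)/(n-1)}$, which exceeds $a(t_j)^{n-1}|\Gamma'|$ unless $|\Gamma'|=0$.

Thus $\operatorname{Per}(E)\geq\operatorname{Per}(E_j)$. Equality forces $|\Gamma'|=0$, trivial slices $E_t$, and a single jump at $t=t_j$, so that $E=E_j$. This proves the claim.

The argument of Kohn and Sternberg \cite{KS89} now gives local minimizers of the Allen-Cahn energy with limit-interface $|\Gamma\times\{t_j\}|$. A diagonal sequence consists of stable solutions with limit-interface $|\Gamma\times\{0\}|$. Its touching set is $F\times\{0\}$.
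\end{example}

\begin{thebibliography}{GLWZ21}

\bibitem[All72]{All72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem[BLPS26]{BLPS26} C. Bellettini, M. M.-C. Li, D. Parise and L. Sarnataro, \emph{Regularity and compactness theory of stable free-boundary minimal hypersurfaces}, arXiv:2610.09596.

\bibitem[DDPS26]{DDPS26} A. Dey, W. Du, D. Parise and L. Sarnataro, \emph{Second order estimates on transition layers for the Allen-Cahn equation with homogeneous Neumann boundary conditions: Part I}, arXiv:2609.32829.

\bibitem[DRP25]{DRP25} A. De Rosa and A. Pigati, \emph{Anisotropic min-max via phase transitions}, arXiv:2512.07039.

\bibitem[Fed70]{Fed70} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. \textbf{76} (1970), 767--771.

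\bibitem[Gas20]{Gas20} P. Gaspar, \emph{The second inner variation of energy and the Morse index of limit interfaces}, J. Geom. Anal. \textbf{30} (2020), 69--85.

\bibitem[Gho93]{Gho93} N. Ghoussoub, \emph{Duality and perturbation methods in critical point theory}, Cambridge University Press, 1993.

\bibitem[GJ86]{GJ86} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 129--169.

\bibitem[GLWZ21]{GLWZ21} Q. Guang, M. M.-C. Li, Z. Wang and X. Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces II: general Morse index bounds and applications}, Math. Ann. \textbf{379} (2021), 1395--1424.

\bibitem[Gua18]{Gua18} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018), 91--133.

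\bibitem[Hie18]{Hie18} F. Hiesmayr, \emph{Spectrum and index of two-sided Allen-Cahn minimal hypersurfaces}, Comm. Partial Differential Equations \textbf{43} (2018), 1541--1565.

\bibitem[HT00]{HT00} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 49--84.

\bibitem[KS89]{KS89} R. V. Kohn and P. Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{111} (1989), 69--84.

\bibitem[Le11]{Le11} N. Q. Le, \emph{On the second inner variation of the Allen-Cahn functional and its applications}, Indiana Univ. Math. J. \textbf{60} (2011), 1843--1856.

\bibitem[LPS24]{LPS24} M. M.-C. Li, D. Parise and L. Sarnataro, \emph{Boundary behavior of limit-interfaces for the Allen-Cahn equation on Riemannian manifolds with Neumann boundary condition}, Arch. Ration. Mech. Anal. \textbf{248} (2024), Paper No. 124.

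\bibitem[LPS26]{LPS26} M. M.-C. Li, D. Parise and L. Sarnataro, \emph{Boundary behaviour of stable Allen-Cahn limit-interfaces in Riemannian manifolds}, arXiv:2610.04833.

\bibitem[LWW17]{LWW17} Y. Liu, K. Wang and J. Wei, \emph{Global minimizers of the Allen-Cahn equation in dimension $n\geq8$}, J. Math. Pures Appl. \textbf{108} (2017), 818--840.

\bibitem[LZ21]{LZ21} M. M.-C. Li and X. Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces I: regularity theory}, J. Differential Geom. \textbf{118} (2021), 487--553.

\bibitem[MNW07]{MNW07} A. Malchiodi, W.-M. Ni and J. Wei, \emph{Boundary-clustered interfaces for the Allen-Cahn equation}, Pacific J. Math. \textbf{229} (2007), 447--468.

\bibitem[MW07]{MW07} A. Malchiodi and J. Wei, \emph{Boundary interface for the Allen-Cahn equation}, J. Fixed Point Theory Appl. \textbf{1} (2007), 305--336.

\bibitem[SS81]{SS81} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

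\bibitem[SZ98]{SZ98} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. \textbf{141} (1998), 375--400.

\bibitem[Ton05]{Ton05} Y. Tonegawa, \emph{On stable critical points for a singular perturbation problem}, Comm. Anal. Geom. \textbf{13} (2005), 439--459.

\bibitem[TW12]{TW12} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals-Cahn-Hilliard theory}, J. Reine Angew. Math. \textbf{668} (2012), 191--210.

\bibitem[Wic14]{Wic14} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. (2) \textbf{179} (2014), 843--1007.

\bibitem[ZZ26]{ZZ26} T. Zhang and Z. Zhu, \emph{Free-boundary minimal varifolds I: zero boundary mass}, arXiv:2611.30322.

\end{thebibliography}

\end{document}
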